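\documentclass[preprint]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title{Existence of the dynamic phase transition on the kagome Ising ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the isotropic kinetic Ising model on the infinite kagome lattice, with Metropolis updates and a symmetric square-wave field, has a dynamic phase transition. For every amplitude $0<h_0<2J$ and sufficiently low temperature, the period-averaged magnetization is close to $\pm1$ at short periods, while the initial state is forgotten exponentially fast at long periods. Relaxation is no faster than a power law at the boundary of the latter regime. We also prove that domain walls at short periods have the Edwards--Wilkinson fluctuations expected in equilibrium. The proof is a renormalization of the walls that does not require the periodic state to be known.
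\end{abstract}

\maketitle

\section{Introduction}

A ferromagnet in an oscillating field follows the field if the period is long and keeps the sign of its magnetization if the period is short. The change between these responses is the dynamic phase transition (DPT), first found in mean-field theory~\cite{Tome}. Simulations of the kinetic Ising model (KIM) place it in the equilibrium Ising class~\cite{Sides,Korniss,Buendia}, as symmetry arguments predict~\cite{Grinstein,Fujisaka}. For the kagome lattice, Demir Vatansever~\cite{Vatansever} located the transition at $0.911(3)$ metastable lifetimes per half-period and measured Ising exponents, including $z=2.17(3)$.

These studies presuppose that dynamic order survives in infinite volume and for infinite time. Analytical results are available for mean-field models~\cite{Xu}. On a lattice, proofs of order without detailed balance generally rest on Toom's mechanism, in which flat walls move ballistically and erode droplets~\cite{Toom,Gray,Swart,Chakraborty}. Specially designed periodic drives can realize it~\cite{Stahl}. In the standard KIM, symmetry forbids a flat wall to drift, and only curvature and fluctuations remove droplets. The available control of such motion at positive temperature relies on the Gibbs measure~\cite{GheissariSly,Ganguly}. The same obstacle is known for symmetric majority rules~\cite{Ponselet,Marcovici}. To our knowledge, the existence of the DPT has not been proved for the standard KIM on any planar lattice.

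The purpose of this work is to prove it for the model of Ref.~\cite{Vatansever}. We show by induction on the time scale that a wall stays thin and follows a stochastic heat equation, so that droplets of every size disappear. This also determines the universality class of the walls. The result concerns low temperatures and does not give the critical exponents at the transition.

We borrow the hierarchy of sparse faults from G\'acs~\cite{Gacs} and the renormalization of a diffusion constant from Bricmont and Kupiainen~\cite{BK}. We also use the exclusion-process picture of a cold wall~\cite{Spohn}, correctors~\cite{KV,Redig}, area martingales~\cite{Lacoin} and Laplace functionals of branching processes~\cite{Iscoe}.

Section~\ref{sec:model} introduces the model and the quantities followed through the induction. Section~\ref{sec:results} states and proves the results, and Sec.~\ref{sec:conclusions} concludes.

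\section{Model and Method Details}
\label{sec:model}

The Hamiltonian and the dynamic order parameter are
\begin{equation}
\mathcal H=-J\sum_{\langle zz'\rangle}\sigma_z\sigma_{z'}-h(t)\sum_z\sigma_z,\qquad
Q=\frac1{2t_{1/2}}\oint M(t)\,dt .
\end{equation}
Here $h(t)=\pm h_0$ changes sign after each half-period $t_{1/2}$, and $M$ is the mean magnetization per site. Each site carries a $+$ clock and a $-$ clock of rate one. When the $\pm$ clock rings, a uniform mark sets the spin to $\pm$ with probability $\min\{1,e^{\pm2\beta(JS+h(t))}\}$, where $S$ is the sum of the four neighbors. This is Metropolis dynamics with random site selection.

The rings and marks define order-preserving maps $\Phi_{s,t}$ from time $s$ to time $t$. The processes $\pi^\pm_t=\Phi_{0,t}(\pm)$, started from the uniform configurations, converge monotonically to periodic states with order parameters $Q_+$ and $Q_-=-Q_+$. Memory is measured by
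\begin{equation}
d(t)=\max_z\Prob[\pi^+_t(z)\ne\pi^-_t(z)] .
\end{equation}
Influence travels along paths of successive rings. A path of duration $u$ and length above $Cu+r$ ends at a given site with probability at most $e^{-r}$. We call this the light cone.

We use affine coordinates. There are \emph{axis sites} $(i,y)\in\mathbb Z^2$ with $i+y$ odd and \emph{chain sites} in $(\mathbb Z+\frac12)^2$. Consecutive chain sites on a vertical line are neighbors, and $(i,y)$ is joined to $(i\pm\frac12,y\pm\frac12)$. Every site has two upper and two lower neighbors. The dynamics is invariant under both coordinate reflections, and under spin reversal combined with a shift by $t_{1/2}$. For short periods, the unit of time is a whole number of periods of total length in $[1,2]$, and the driven system is observed at integer times.

Let $[f]$ be the configuration that is minus exactly where $y<f(x)$, and let $\sigma_s=\Phi_{0,s}[f]$. In the unit column at $x$, let $H^+_s(x)$ be the height of the highest site with $\sigma_s\ne\pi^+_s$, and $H^-_s(x)$ that of the lowest site with $\sigma_s\ne\pi^-_s$. These are the top and bottom of the wall, and both increase with $f$. In moments we clip them to $f(x)\pm(s+1)^2$.

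Fix exponents $0<\delta\ll\alpha\ll\kappa\ll\gamma\ll a=1/100$, each a sufficiently small multiple of the next. Put $b=\frac12+\delta$, $b'=\frac12+\frac\delta2$ and
\begin{gather}
N_t=t^{1/4}\log^3t,\qquad R_t=t^{1/2}\log^6t,\qquad \tau_t=\lceil t^a\rceil,\\
\cF_t=\{f:\ |f(x)-f(x')|\le(\tfrac12+1/\log t)\,|x-x'|^b\}.
\end{gather}
Let $p_s$ be the heat kernel of $D\partial_x^2$. The induction concerns five statements, with constants $D=D_t$ and $\Gamma_t$. They are required for all $f\in\cF_t$, $s\le t$, $x$ and $z$.
\begin{itemize}
\item[$(A_t)$] $|\E H^+_s(x)-p_sf(x)|\le t^{1/4-a}$.
\item[$(B_t)$] $|\int{\rm Cov}(H_s^+(x),H_s^+(x'))\,dx'-\Gamma_ts|\le t^{1-a/2}$.
\item[$(C_t)$] If $f^-\le f^+$ in $\cF_t$ differ by at most $t^{1/4-\kappa}$ within distance $\sqrt t\log t$ of $x$, then $\Phi_{0,t}[f^\pm]$ agree in all columns within $\sqrt t$ of $x$, except with probability $t^{-\kappa/2}$.
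\item[$(E_t)$] $\Prob[\Phi_{-1,t}(\pm)(z)\ne\Phi_{0,t}(\pm)(z)]\le\exp(-\log^2t)$.
\item[$(F_t)$] $\Prob[\pm(H^\pm_s(x)-p_sf(x))>N_t]\le\exp(-\log^{3/2}t)$.
\end{itemize}
Compare $(A)$ and $(B)$ at scales $t\le t'\le2t$, with $s=t$ and $f=t^{1/4}\cos(x/\sqrt t)$. Summing over dyadic scales gives
\begin{equation}\label{eq:const}
|D_t-D_{t'}|\le Ct^{-a},\qquad|\Gamma_t-\Gamma_{t'}|\le Ct^{-a/2}\qquad(t'\ge t).
\end{equation}
These constants therefore stay near their initial values and converge.

At scale $T$, a quantity is \emph{negligible} if it is $O(\exp(-c\log^{3/2}T))$, and an event is \emph{likely} if its complement has negligible probability. Likely statements hold simultaneously in any region of polynomial size, and light cones allow us to ignore the rest of the plane. By Markov's inequality, likely events likely remain so after conditioning on the past. We stop martingales when a likely bound fails, which changes expectations negligibly.

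We use two standard tools. Freedman's inequality~\cite{Freedman} bounds the probability that a martingale with jumps at most $B$ and predictable variation at most $V$ rises by $r$ by $\exp[-r^2/2(V+Br)]$. Strassen's theorem~\cite{Strassen} couples two random vectors within distance $r$, except with probability $q$, if $\Prob(X\in A)\le\Prob({\rm dist}(X',A)\le r)+q$ for every closed $A$.

\section{Results and discussion}
\label{sec:results}

\noindent\textbf{Theorem.} \emph{Let $0<h_0<2J$ and $0<\epsilon_0<1$. There are $\beta_0<\infty$ and $t_->0$ such that the following hold for every finite $\beta\ge\beta_0$.}

\emph{(a) If $t_{1/2}\le t_-$, then $Q_+\ge1-\epsilon_0$. The magnetizations of $\pi^\pm_t$ approach their limit cycles with error $O(\exp(-c\log^2t))$.}

\emph{(b) If $t_{1/2}\le t_-$ and $f=0$, the finite-dimensional distributions of $T^{-1/4}H^\pm_T(x\sqrt T)$ converge to those of $Z_1(x)$, where}
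\begin{equation}\label{eq:EW}
\partial_sZ=D\,\partial_x^2Z+\sqrt\Gamma\times(\text{space-time white noise}),\qquad Z_0=0,\qquad D,\Gamma>0 .
\end{equation}

\emph{(c) There is $t_c\in[t_-,\infty)$ such that, for $t_{1/2}>t_c$, $d(t)$ decays exponentially, the periodic state is unique and $Q=0$. At $t_{1/2}=t_c$, $d(t)\ge ct^{-2}$ along multiples of the period.}

\medskip
We first verify the five statements on a bounded range of scales. We then show that they keep walls thin and influence local, and use this to pass to the next scale. Long periods are treated last.

\subsection{Walls at zero temperature}
\label{sec:zero}

In the \emph{reference dynamics}, a $\pm$ ring is accepted if $\pm S>0$ and rejected if $\pm S<0$. Ties flip at a rate $\nu\in[\frac12,2]$. Then $\pi^\pm\equiv\pm$ and $(E_t)$ is trivial. In this subsection, likely events fail with probability $O(\exp(-c\log^2t))$.

Call a configuration \emph{directed} if the lower neighbors of every minus site are minus. The reference dynamics preserves this property, and $[f]$ has it for $f\in\cF_t$. A directed wall crosses axis $i$ at an integer height $y_i$, with steps $\zeta_i=y_{i+1}-y_i=\pm1$. It crosses the next chain at height $y_i$ or $y_{i+1}$, which we record as $\omega_i={\rm L}$ or ${\rm R}$.

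Each $\omega_i$ flips independently at rate $\nu$. A flip of an axis site exchanges $\zeta_{i-1}$ and $\zeta_i$ and leaves $\omega$ unchanged. It has rate $\nu c_i$, where $c_i=\mathbf 1\{\omega_{i-1}={\rm L},\,\omega_i={\rm R}\}$. The steps are thus stirred in a dynamical environment. We label them and realize exchanges by rings of rate $2\nu c_i$ followed by fair coins.

\emph{Correctors.} The environment seen from a label has the product law as an invariant law, and it approaches that law exponentially fast from any initial value (see also Ref.~\cite{Redig}). To see this, refresh each $\omega_i$ by a fair coin at rate $2\nu$, and let the label inspect three variables at each jump attempt. A variable refreshed since time zero and since its last inspection is conditionally a fair coin. By time $u/2$ all variables within distance $Cu$ have been refreshed. The number inspected since their last refreshment is dominated by an infinite-server queue. Two independent such queues are empty together at some time in $[u/2,u]$, after which the environments can be coupled. These assertions fail with probability $O(e^{-cu})$.

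Integrating the semigroup therefore solves the Poisson equation. Let $\mathcal L$ be the generator of a label $j$ together with $\omega$. We obtain bounded, translation-covariant functions $\chi_j,\tilde\chi_j$, whose dependence on $\omega_i$ is $O(e^{-c|i-j|})$, such that
\begin{equation}
\Xi_j=j+\chi_j,\qquad\mathcal L\Xi_j=0,\qquad\mathcal L(\tfrac12\Xi_j^2+\tilde\chi_j)=D_0 .
\end{equation}
The increment $\lambda_j=\Xi_j-\Xi_{j-1}$ is the limiting mean distance between coalescing walkers from $j-1$ and $j$, so it is nonnegative. With probability at least $c$ these walkers are more than $2\|\chi\|_\infty+1$ apart at time one. The martingale property then gives $\lambda_j\ge\lambda_*>0$, and hence $D_0>0$.

Two labels \emph{meet} when they occupy a ringing bond together. Until then, the difference of their $\Xi$ values is a nonnegative martingale with bounded jumps. In each unit of time, with probability at least $c$, it jumps by at least $\lambda_*$ or the labels meet. Stopping it at level $\sqrt u$ gives
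\begin{equation}\label{eq:meet}
\Prob(\text{labels at distance $r$ do not meet by time $u$})\le Cr/\sqrt u .
\end{equation}

\emph{Mean and fluctuations.} For a smooth weight $\varphi=-\psi'$ set
\begin{equation}
\cM_\varphi=\sum_j\Big\{[\psi(j-1)-\psi(j)]\,y_j+[\psi(\Xi_j)-\psi(j)+\psi''(j)\tilde\chi_j]\,\zeta_j\Big\}.
\end{equation}
Then $\cM_\varphi=\langle\varphi,y\rangle+O(\|\varphi\|_1)$, where norms include suprema over bounded neighborhoods. Summation by parts and Taylor's formula show that its drift is $D_0\cM_{\varphi''}+O(\|\varphi''\|_1)$. Its quadratic variation has rate $O(\|\varphi\|_2^2)$. Where $\varphi\equiv1$, an axis flip changes it by $\pm2\lambda_j$.

Take $\varphi=p_{s-u+1}(\cdot-x)$ at time $u$. Then $y_s(x)-p_sy_0(x)$ equals $O(\log t)$ plus a martingale with bounded jumps and variation $O(\sqrt t)$. This proves $(A_t)$, and $(F_t)$ with $t^{1/4}\log t$ in place of $N_t$. The difference of two such kernels at distance $\ell$ has variation $O(\ell)$. Hence, likely,
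\begin{equation}\label{eq:runs}
y_s(x+\ell)-y_s(x)=p_sy_0(x+\ell)-p_sy_0(x)+O(\sqrt\ell\log t)\qquad(\ell\ge\log^4t).
\end{equation}
In particular, runs of equal steps are shorter than $\log^4t$.

\emph{Locality.} Given the whole environment, the mean height solves $\dot y_i=\nu c_i(y_{i+1}-2y_i+y_{i-1})$. It is an average of $y_0$ over a martingale walk with bounded rates, which likely stays within $\frac12\sqrt t\log t$. Suppose two directed walls agree within this distance of $x$. Their maximum and minimum are ordered, and their mean heights near $x$ differ negligibly up to time $t$. Thus the two walls likely agree in column $x$ throughout.

Resampling the marks of one site during one unit of time changes a wall only locally. In the Doob decomposition over these variables, every term of a covariance between columns more than $R_t$ apart is therefore negligible.

\emph{Variance.} Represent the height at $x$, and its integral over distance $R_t$, by the martingales above. The integral in $(B_t)$ becomes
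\[
\int_0^s\sum_ip_{s-u+1}(i-x)\,\E q_i(u)\,du+O(t^{3/4}\log^Ct),\qquad
q_i=\nu c_i\lambda_i^2(\zeta_i-\zeta_{i-1})^2+\nu\Big(\sum_j\zeta_j\nabla_i\chi_j\Big)^2,
\]
where $\nabla_i$ is the change under a flip of $\omega_i$. The terms with $\zeta_j^2$ depend only on $\omega$, and their mean converges exponentially to a constant $\Gamma_0>0$.

The other terms have the form $\E[k(\omega)\zeta_j\zeta_{j'}]$ with $j\ne j'$. Trace the labels backward through the environment, which is locally stationary and reversible on $[u/2,u]$ up to a negligible error when $u\ge\sqrt t$. Labels that have met are exchangeable. By Eq.~(\ref{eq:meet}), we may replace $\zeta_{j'}$ by an average of $t^{1/10}$ nearby steps, with error $O(t^{-0.15})$. That average is $O(t^{-0.04})$ by Eq.~(\ref{eq:runs}). This proves $(B_t)$.

\emph{Coalescence.} For two ordered walls that differ at finitely many sites, the difference $W$ of their values of $\cM_1$ is a martingale with bounded jumps. We claim $W\ge0$. It suffices to consider a single differing site. If the environments agree, $W=\sum_j\lambda_j(y_j^+-y_j^-)\ge0$. If only $\omega_i$ differs, share the other variables and couple the heights monotonically until $\omega_i$ is refreshed. Order is preserved: for $\zeta_i=1$, say, the heights $y^+_{i+1}$ and $y^-_i$ cannot move before then. Optional stopping proves the claim.

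Now use the same marks for two walls that are within $O(1)$ of $\cF_t$ and differ at one site. Their gap is likely at most $U=3t^{1/4}\log t$. It\^o's formula for $(W+1)\log(W+1)$ gives
\begin{equation}\label{eq:ito}
\E\int_0^t\frac{d[W]}{W+1}\le C\log t .
\end{equation}
Divide time into blocks of length $\log^2t$, and let $n_k$ count the axes at which the heights differ at some time in block $k$. A differing chain site likely disappears within a block unless it is next to such an axis. Hence $W\le CUn_{k-1}\log^2t$ during block $k$.

When heights differ at an axis, the upper wall has a corner within distance $3\log^4t$ at which they also differ. With probability at least $c$, this corner flips in that wall alone within unit time. The left side of Eq.~(\ref{eq:ito}) is therefore at least $(U\log^Ct)^{-1}\E\sum_kn_k/n_{k-1}$. If the walls still differ at time $t$, the arithmetic--geometric mean inequality bounds this sum below by $ct/\log^2t$. They thus differ at time $t$ with probability at most $t^{-3/4}\log^Ct$.

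Interpolate between $f^-$ and $f^+$ through $\min(f^+,f^-+r)$, $r\ge0$. Only $O(t^{3/4-\kappa}\log t)$ sites change in the window of $(C_t)$, and locality disposes of the others. A union bound proves $(C_t)$.

\emph{Healing.} Thermal droplets create overhangs, so we must also control undirected walls. Put $w=\sqrt t\log^2t$. A configuration has a \emph{core} of width $r$ at $(0,0)$ if it is a directed wall through that point in the square of radius $r$. It is \emph{pinched} there if, within distance $t^4$, it is plus above $2\max(|x|,w)^b$ and minus below $-2\max(|x|,w)^b$. We claim:
\begin{itemize}
\item[(Z)] A pinched core of width $w$ likely keeps width $w/2$ up to time $t$, and has width $3w/2$ at time $t$.
\end{itemize}

Enclose the configuration between its closest directed upper and lower bounds, called frames. They agree on $|x|\le0.9w$, so locality gives the first assertion. Divide time into rounds of length $t^{1/6}$. Suppose that the frames differ at an axis site in $|x|\le3w$ and at none of its neighbors. The true configuration agrees with one frame there, so we may change the other frame at that site. We perform this \emph{cut} at most once per round, at the first opportunity.

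Let $\varphi$ be a bump of width $O(w)$ equal to one on $|x|\le4w$. The difference of $\cM_\varphi$ between the frames starts below $Cw^{1+b}$ and stays above $-Cw$. Its total drift is $O(tw^{b-1})$, and its martingale part is likely $O(\sqrt{wt}\log t)$. Each cut lowers it by at least $2\lambda_*$. There are therefore likely at most $t^{3/4+\delta}$ cuts. A cut at time $u$ adds $O(\min\{1,\ell/(s-u)\})$ to Eq.~(\ref{eq:runs}), so runs remain shorter than $\log^4t$ for $s\ge t/2$.

Suppose that, at the start of a round after $t/2$, the frame heights differ somewhere in $|x|\le2w$, say to the right of the origin. We show that this round has a cut with probability at least $c$. It suffices to obtain an axis where the heights differ while they agree at both adjacent axes, since a bounded number of chain updates then permits a cut.

Let $*$ denote the first step, to the right of the origin, that is up in the upper frame and down in the lower one. If the two common steps before it are unequal, two axis flips move $*$ to their left. Flipping the corner between these two steps in one frame closes the gap there and isolates the preceding axis. This sequence, with the necessary chain updates, has probability at least $c$ in unit time.

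If the two common steps are both up, $*$ follows one down step of the lower frame until either an axis is isolated or the two steps before $*$ become unequal. The latter happens, at the latest, when the preceding down step comes within distance two. By Eq.~(\ref{eq:meet}) and the bound on runs, this occurs within half a round with probability tending to one. Two common down steps are treated with the upper frame.

There are $t^{5/6}/2\gg t^{3/4+\delta}$ rounds after $t/2$. Likely, therefore, one of them starts with equal frame heights throughout $|x|\le2w$. The true configuration is then directed there. Enclosing it in new frames and using locality proves (Z).

\subsection{The driven system at bounded scales}
\label{sec:base}

Consider a fixed finite space-time region. As $\beta\to\infty$, rings with $S\ne0$ act as in the reference dynamics, because $h_0<2J$. As $t_{1/2}\to0$, the rings fall in distinct periods with probability tending to one. Given these periods, the signs of the field at the rings are independent fair coins, so ties are accepted with probability $(1+e^{-2\beta h_0})/2$. The two dynamics can thus be coupled in the region, for all initial states, with probability tending to one.

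Choose a large constant $K$, then a large $t_0$, then a large $T_1$. From now on $w=\sqrt{t_0}\log^2t_0$. All estimates of Sec.~\ref{sec:zero} have room to spare. For large $\beta$ and small $t_{1/2}$, the driven system therefore satisfies the five statements for $\sqrt{t_0}\le t\le T_1$. It satisfies $(E_t)$ for all $t\le T_1$, with an arbitrarily small sum of the left sides.

Each of the following also fails with probability at most $\exp(-\log^{3/2}t_0)$, for any initial state.
\begin{itemize}
\item[(P)] Uniform configurations remain uniform within distance $2t_0^4$ up to time $t_0^2$.
\item[(Z)] The healing statement holds with $t=t_0$.
\item[(S)] A pinched core of width $w/3$ follows the heat flow within $Ct_0^{1/4}\log t_0$, up to time $t_0$ and distance $\sqrt{t_0}$.
\item[(L)] Two configurations that are directed within distance $t_0^4$, and agree within $R_{t_0^2}$ of a column, agree in that column up to time $t_0^2$.
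\end{itemize}

\subsection{Thinness and locality}
\label{sec:thin}

Let $T\ge\sqrt{T_1}$ and assume the five statements below $T$. Fix $f\in\cF_T$, and put $\tau=\tau_T$ and $\rho=T^{2a}$. By Eq.~(\ref{eq:const}), we may use in every $(F_v)$ a single constant $D=D_t$ with $t\ge\sqrt T$.

Except with probability $O(\exp(-c\log^2T))$, three things hold.
\begin{itemize}
\item[(i)] Paths of duration $u$ have length at most $C(u+\tau)$.
\item[(ii)] $\Phi_{s,s'}(\pm)=\pi^\pm_{s'}$ whenever $s'\ge s+\tau$.
\item[(iii)] Every vertical segment of length $\rho$ contains a site with $\pi^+\ne\pi^-$. Hence $H^+\ge H^--\rho$.
\end{itemize}
Summing $(E_u)$ gives (ii), and also $\Prob(\pi^+\ne\pi^-)\ge\frac12$ at every site. Statement (iii) follows because, under (i) and (ii), sites $C\tau$ apart are determined by independent marks.

These facts give a \emph{restart rule}. If $H^+_s\le g$ for a H\"older profile $g$, then
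\begin{equation}\label{eq:restart}
\sigma_{s'}\ge\Phi_{s,s'}[g+C\tau]\qquad(s'\ge s+\tau),
\end{equation}
so $H^+$ stays below the top of the restarted wall. Indeed, at time $s+\tau$ the left side takes the largest possible value above $g+C\tau/2$, and the right side takes the smallest possible value below it. Before that time, (i) gives $H^+\le g+C\tau$. The same holds for $H^-$. Three restarts and $(F)$ show that likely
\begin{equation}\label{eq:global}
|H^\pm_s-p_sf|\le4N_T\qquad(s\le T).
\end{equation}

To prove that the wall is much thinner than this, define the envelopes
\begin{equation}
F^\pm_s(x)=\pm\sup_{x'}\big\{\pm[H^\pm_s(x')-p_sf(x')]-|x-x'|^{b'}\big\},
\end{equation}
with $x'$ in the region under consideration. For $v\le T/2$, the H\"older constants of $\cF_v$ and $\cF_T$ differ by at least $c/\log^2v$. Since $b'<b$, each of $p_sf+F_s^\pm$ is within $\log^Cv$ of a profile $g^\pm\in\cF_v$.

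The box of scale $v$ at $(x,s)$, for $\sqrt{t_0}\le v\le T$, is the square of radius $2v^2$ about $(x,p_sf(x)+F^+_s(x))$ during $[s,s+v]$. There is a \emph{fault} of scale $v$ at $(x,s)$ if one of the following occurs in this box.
\begin{enumerate}
\item Statement (i) fails with $\tau_v$ in place of $\tau$, or $\Phi_{s_1,s'}(\pm)$ depends on $s_1\in[s,s'-\tau_v]$.
\item $v\le T/2$, and a wall restarted from $[g^\pm\pm C\tau_v]$ violates the bound in $(F_v)$.
\item $v=t_0^2$, and one of (P), (Z), (S), (L) fails.
\end{enumerate}
Given the past, a fault has negligible probability at scale $v$.

When we compare two processes, we count the faults of both and add a fourth kind. Take the maximum and minimum of their four profiles $g^\pm\in\cF_t$, widened by $C\tau_t$. A \emph{miss} at $(x,s)$ means that these satisfy the assumption of $(C_t)$ but their restarts fail its conclusion. Put $n=\lceil\log^3t\rceil$. A fault of scale $nt$ occurs at $(x,s)$ if at least $\log t$ of the times $s+jt$, $0\le j<n$, have a miss on the grid of mesh $\sqrt t$ within distance $t^{1/2+\kappa/10}$ of $x$. The union bound for this event is $(Cnt^{-2\kappa/5})^{\log t}$, which is negligible.

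\medskip\noindent\textbf{Lemma 1.} \emph{Put $Y=\sqrt{t_0}/\log t_0$ and assume Eq.~(\ref{eq:global}). Let $x_s$ be an integer path starting at time zero that meets no fault and satisfies $|x_s-x_{s'}|\le C|s-s'|^{1/4}$. Then there is always a core of width $w/3$ at $x_s$. Writing its height as $p_sf(x_s)+\bar y_s$, we have}
\begin{equation}\label{eq:bowtie}
\pm[H^\pm_s(x)-p_sf(x)-\bar y_s]\le\tfrac12\max(|x-x_s|,Y/K)^{b'} .
\end{equation}
\emph{For each scale $v$, the restart rule holds with $\tau_v$ within distance $v^2$ of the core.}

\emph{Proof.} We use induction on $s$. The absence of faults of the first kind at earlier points of the path equates the uniform processes at successive lags. This gives (ii) locally with lag $\tau_v$, and hence the restart rule. Together with (P), it also gives $\pi^\pm\equiv\pm$ near the core. Equation~(\ref{eq:bowtie}) at earlier times then shows that the core was pinched. Applying (Z) at multiples of $t_0$ maintains a core along the path.

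It remains to bound the left side of Eq.~(\ref{eq:bowtie}) at time $s$. We first bound it by $X^{b'}/4$ on $|x-x_s|\le X$, by downward induction on $X\ge Y$. For $X\ge\sqrt T$ this follows from Eq.~(\ref{eq:global}). Otherwise put $v=\lfloor(X/K)^2\rfloor$. The bound at distance $v^2$ confines the wall to the box of scale $v$. Since there is no fault,
\begin{equation}\label{eq:comparison}
\pm F^\pm_{s'+u}\le\pm p_uF^\pm_{s'}+2N_v\qquad(u\le v,\ s'+u\le s)
\end{equation}
within distance $v$ of the path. Columns beyond $v^2$ do not affect these envelopes, because of the factor $\frac12$ in Eq.~(\ref{eq:bowtie}).

During the last $2K^8X^2$ time units, the path has moved by less than $\sqrt v$. At these earlier times the gap $\cG=F^+-F^-$ is therefore at most $C(\sqrt v+|x-x_s|)^{b'}$. Iterate Eq.~(\ref{eq:comparison}) backward along a Gaussian random walk. Stop when it crosses $x_s$, after time $(K^4X)^2$, or at time zero, where $F^\pm=O(1)$.

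Put $r=|x-x_s|+\sqrt v$. The walk survives the full time with probability $O(r/K^4X)$, its mean distance on survival is $O(r)$ before conditioning, and its mean overshoot on crossing is $O(\sqrt v)$. H\"older's inequality gives, at $s'=s-(KX)^2$,
\begin{equation}
\cG_{s'}(x)\le Cr(K^4X)^{b'-1}+Cv^{b'/2}+CK^{10}N_v .
\end{equation}
Now iterate Eq.~(\ref{eq:comparison}) from $s'$ to $s$, or from zero if $s'<0$. The functions $p_{s-s'}F^\pm_{s'}$ have slope $O((KX)^{b'-1})$. On $|x-x_s|\le X$, the highest top therefore exceeds the lowest bottom, after subtraction of $p_sf$, by at most
\[
C\big[X(KX)^{b'-1}+KX(K^4X)^{b'-1}+v^{b'/2}+K^{10}N_v\big]\le CK^{-1/3}X^{b'} .
\]
The core lies between them, so the required bound holds for large $K$.

For $|x-x_s|\le Y$, the top and bottom now both lie on the core. Apply (S) from time $\max(0,s-t_0)$. The oscillation is at most $CYt_0^{(b'-1)/2}+Ct_0^{1/4}\log t_0$, which is $o((Y/K)^{b'})$. This proves Eq.~(\ref{eq:bowtie}). \hfill$\square$

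\medskip
We next find such paths. Put $\ell_0=t_0^6$, $\ell_{k+1}=\ell_k^{300}$ and $m=10^4$. The level of a fault of scale $v$ is the least $k$ with $v\le\ell_k$. A point $(x,s)$ is a \emph{$k$-defect} if it has a fault of level $k$, or if within distance $\ell_k$ it has $m$ defects of level $k-1$ at mutual distances at least $\ell_{k-1}^4$.

Evaluate each fault or miss using only the marks in a slightly enlarged box; light-cone failures are already faults. Unfolding the definition of a defect then gives events that read disjoint sets of marks, although each is specified by the past. Their joint probability is at most the product of their conditional bounds. Indeed, assign to each event its bound before its starting time and its conditional probability afterward. The product of these processes is a supermartingale, because their increments use independent marks.

The resulting union bounds $q_k$ for a $k$-defect satisfy
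\begin{equation}
q_k\le\exp(-c\log^{3/2}\ell_k)+(9\ell_k^2q_{k-1})^m .
\end{equation}
Since $m>300^{3/2}$, it follows that $q_k\le2\exp(-c\log^{3/2}\ell_k)$.

Call a point \emph{$k$-quiet} if its distance from every $j$-defect, $j\ge k$, is at least $\ell_j^{20}+2\ell_k$. If $\ell_{k_*-1}^6\le T^a<\ell_{k_*}^6$, then likely every point is $k_*$-quiet.

\medskip\noindent\textbf{Lemma 2.} \emph{If $(x,s)$ is within $\ell_k$ of a $k$-quiet point, a path as in Lemma 1 ends at time $s$ within $\ell_{k-1}^6$ of $x$, and exactly at $x$ if $k=0$. Consequently, likely, both $H^\pm_s$ are within $C\rho$ of one adapted profile in $\cF_{T/2}$, for all $s\le T$.}

\emph{Proof.} Start with a constant path above the highest level of defects and descend through the levels. Suppose that the path avoids $(j+1)$-defects. Divide time into blocks of length $\ell_{j+1}/4$. In two successive blocks, the nearby $j$-defects are covered by $m$ squares of radius $\ell_j^4$. Some horizontal offset in $[0,\ell_j^5]$ avoids them by a margin $\ell_j$. Each block also contains an interval of length $\ell_j^{20}/2$ that avoids their time projections by this margin, and we change offsets during it. For $j\ge k$, quietness lets us return to offset zero at the end.

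The corrections at lower levels are smaller than the margin. In time $u$ the path moves by at most $1+\sum_j\min(\ell_j^5,2u\ell_j^{-15})\le Cu^{1/4}$. Finally, Lemma 1 with $k=k_*$ gives $F^+-F^-\le\rho$ everywhere, and (iii) completes the proof. \hfill$\square$

\medskip\noindent\textbf{Lemma 3.} \emph{(a) Consider two processes started from profiles in $\cF_T$ that have the same marks and the same $\pi^\pm$ from time $s$ on. Likely, for $\sqrt T\le u\le T$, agreement within $R_u$ of column $x$ at time $s$ implies agreement in that column up to time $\min(s+u,T)$.}

\emph{(b) Resampling the marks of one site during a unit of time likely leaves $H^\pm_s(x)$ unchanged, unless that site is within $2R_T$ of $x$ horizontally and within $5N_T$ of the heat flow of $f$ vertically. In particular, covariances at distances above $4R_T$ are negligible.}

\emph{Proof.} Put $u_k=\ell_k^{1/3}$. We show by induction that, around a $k$-quiet point, an interval of agreement shrinks by at most $R_{u_k}$ in time $u_k$. For $k=0$, both walls are directed by Lemmas 1 and 2, and (L) applies.

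Consider a region in which every point is $k$-quiet. Suppose that the shrinkage in time $t\ge u_k$ is at most $r\le R_t$. On an interval of agreement, Lemmas 1 and 2 show that the four profiles differ by less than $t^{1/4-\kappa}$. A step without a miss therefore shrinks the interval by at most $3\sqrt t\log t$. As there are no faults, $n=\lceil\log^3t\rceil$ steps shrink it by at most
\[
r'=3n\sqrt t\log t+(1+\log t)\,r,\qquad\text{so that}\qquad
\frac{r'}{\sqrt{nt}}\le4\log^{5/2}t+\frac r{2\sqrt t}.
\]
Iteration bounds the shrinkage in any time $u\ge u_k^2$ by $\sqrt u\log^5u$.

Around a $(k+1)$-quiet point, all relevant points are $k$-quiet outside at most $m$ time intervals of length $\ell_k^{21}$. During those intervals we use the light cone of scale $\ell_k^{21}$ along the path of Lemma 2. This suffices because disagreements are confined to the walls. The total shrinkage is at most $(m+1)\sqrt{u_{k+1}}\log^5u_{k+1}+Cm\ell_k^{21}\le R_{u_{k+1}}$. This closes the induction, and the bound for a $k_*$-quiet region gives (a).

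For (b), after time $\tau$ the uniform processes agree again, and all differences lie within $C\tau$ of the resampled site. If that site is vertically far from the wall, no difference remains, by Eq.~(\ref{eq:global}). If it is horizontally far from $x$, use (a). The Doob decomposition gives the covariance bound. \hfill$\square$

\subsection{Passing to the next scale}
\label{sec:step}

Let $T>T_1$ and assume the five statements below $T$. Put $t_*=\lfloor T^{1-\alpha}\rfloor$, $D=D_{t_*}$ and $\Gamma=\Gamma_{t_*}$.

Take a step $t$ equal to $t_*$ or $\lfloor T^{1-\gamma}\rfloor$. Let $g_j\in\cF_{T/2}$ approximate the wall at time $jt$, as in Lemma 2, with $g_0=f$. With $\Delta_j=g_{j+1}-p_tg_j$,
\begin{equation}\label{eq:duhamel}
g_j=p_{jt}f+\sum_{i<j}p_{(j-1-i)t}\Delta_i .
\end{equation}
At the next step, the wall lies between the restarts from $g_j\pm C\rho$. These have the same law up to a vertical shift, and the restart from $g_j$ also lies between them. Let $\E_j$ denote conditioning at time $jt$, and let $\Delta[g]=H^+_t[g]-p_tg$ for a restarted wall. Then, likely,
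\begin{equation}\label{eq:increment}
|\Delta_j|\le2N_t,\qquad\E_j\big|\Delta_j(x)-\Delta[g_j](x)\big|\le C\rho .
\end{equation}
Thus $(A_t)$ gives $|\E_j\Delta_j|\le t^{1/4-a/2}$. Statement $(B_t)$ and Lemma 3 give
\begin{multline}\label{eq:cov}
{\rm Cov}_j(\langle\varphi,\Delta_j\rangle,\langle\psi,\Delta_j\rangle)=\Gamma t\langle\varphi,\psi\rangle\\
+\|\varphi\|_1\,O\big(t\log^CT\,{\rm osc}\,\psi+t^{1-a/2}\|\psi\|_\infty+\rho N_t\|\psi\|_1\big),
\end{multline}
where ${\rm osc}$ is the largest oscillation over distance $4R_t$.

\emph{Gaussian approximation and $(F_T)$.} Use $t=\lfloor T^{1-\gamma}\rfloor$ and $\epsilon=t/T$. Measure lengths in units of $\sqrt T$ and heights in units of $T^{1/4}$. The total drift in Eq.~(\ref{eq:duhamel}) is $O(\epsilon)$, and the martingale increments are at most $\epsilon^{1/4}\log^CT$. Inserting heat kernels in Eq.~(\ref{eq:cov}) shows that their conditional covariances differ from those of the increments of Eq.~(\ref{eq:EW}) by a total of $O(\epsilon^{1/3})$. In the original units, Freedman's inequality gives, likely,
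\begin{equation}\label{eq:freedman}
|H_s^\pm-p_sf|\le T^{1/4}\log T\qquad(s\le T).
\end{equation}

Now fix a time and at most $T^{4\kappa}$ points. Replace the martingale increments one at a time by the Gaussian ones. Taylor's formula bounds the total error for a test function by $T^{C\kappa}\epsilon^{1/5}$ times its $C^3$ norm. We apply this to mollified indicators and use Strassen's theorem. Since $\kappa\ll\gamma$, there is a coupling at these points with
\begin{equation}\label{eq:gauss}
\Prob\big(\max|H_s^\pm-p_sf-Z_s|>T^{1/4-2\kappa}\big)\le T^{-\kappa}.
\end{equation}

To improve the probability in Eq.~(\ref{eq:freedman}), restart whenever $H^+-p_sf$ first exceeds a new multiple of $T^{1/4}\log^2T$, in a window that shrinks with the light cone. The overshoot is $O(\tau)$. Reaching $N_T$ requires at least $\frac12\log T$ successive restarted walls to violate Eq.~(\ref{eq:freedman}). Including the failure of the restart rule, this has probability $O(\exp(-c\log^2T))$. The same applies to $H^-$, and $(F_T)$ follows.

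\emph{Coalescence.} Keep this step and the rescaled units. Start from the two profiles in $(C_T)$, and put $\cG_j=g^+_j-g^-_j$, which is nonnegative up to $O(\rho T^{-1/4})$. We first show that at any prescribed time $s_*\in[\frac12,1]$,
\begin{equation}\label{eq:smallgap}
\Prob\Big(\sup_{|x|\le4}\cG>T^{-2\kappa}\Big)\le T^{-3\kappa/4}.
\end{equation}

Put $\lambda=\epsilon^{1/10}$. Where $\cG_j\ge\lambda/2$, Lemma 3(b) shows that no site's marks affect both restarted walls, so their cross covariance is negligible. Split a weight $\varphi$ smoothly into a part supported on $\{\cG_j\ge\lambda/2\}$ and a part supported on $\{\cG_j\le\lambda\}$. Apply Cauchy--Schwarz to the cross covariance of the second part. For the weights below, Eq.~(\ref{eq:cov}) gives
\begin{equation}\label{eq:var}
{\rm Var}_j\langle\varphi,\Delta^+_j-\Delta^-_j\rangle\ge2\Gamma\epsilon\int_{\cG_j\ge\lambda}\varphi^2-\epsilon^{1.05}.
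\end{equation}

Choose
\[
\varphi_s(x)=K'U\theta^{-1}\,{\rm sech}\,r,\qquad\theta=s_*-s+\epsilon^{1/100},\qquad r={\rm dist}(x,[-5,5])/\sqrt\theta,
\]
where $U=\log^4T$ bounds $\cG$ on bounded intervals. Then
\[
(\partial_s+D\partial_x^2)\varphi\le\theta^{-1}\varphi\,(1+D-\tfrac12r\tanh r).
\]
The right side is negative for large $r$ and at most $C\varphi^2/K'U$ otherwise. The increment $X_j$ of $\langle\varphi,\cG\rangle$ therefore satisfies $|X_j|\le1$ and
\[
\E_jX_j\le\frac{C\epsilon}{K'}\int_{\cG_j\ge\lambda}\varphi^2+\epsilon^{1.05}.
\]
Use $e^{-X}\ge1-X+X^2/3$ and Eq.~(\ref{eq:var}), with $K'$ large. Then $\E\exp(-\langle\varphi,\cG\rangle)$ decreases by at most $C\epsilon^{0.05}$ in total. Its initial value is at least $1-T^{-\kappa}\log^CT$. Except with probability $T^{-3\kappa/4}$, the final gap thus satisfies $\int_{-5}^5\cG\le C\epsilon^{1/100}$. H\"older continuity gives $\cG\le\epsilon^{1/400}$ on $[-4,4]$, proving Eq.~(\ref{eq:smallgap}).

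Return to the original units and put $t_1=\lfloor T/\log^{20}T\rfloor$. At each of the times $T-2t_1$ and $T-t_1$, if the gap is small, apply $(C_{t_1})$ to windows covering $|x|\le2\sqrt T$. Each attempt fails with conditional probability at most $T^{-\kappa/2}\log^CT$. After a success, Lemma 3 preserves agreement on $|x|\le\sqrt T$ until time $T$. The total failure probability is at most $2T^{-3\kappa/4}+T^{-\kappa}\log^CT$. This proves $(C_T)$.

\emph{Mean and variance.} Here the symmetry of the drive enters. Use the step $t=t_*$ and put $n=\lfloor T/t\rfloor$. Define on $\cF_t$ the normalized errors
\[
\Psi_A(g)=t^{a-1/4}\,\E\Delta[g](0),\qquad
\Psi_B(g)=t^{a/2-1}\Big[\int{\rm Cov}(\Delta[g](0),\Delta[g](x))\,dx-\Gamma t\Big],
\]
and let $\Psi$ be either. Then $|\Psi|\le1$. Suppose that $g'$ differs from $g$ by a constant plus $O(\rho)$ on $|x|\le6R_t$. Remove the constant, clip $g'$ to $g\pm C\rho$ using Lemma 3, and argue as for Eq.~(\ref{eq:increment}). This gives $|\Psi(g)-\Psi(g')|\le T^{-\kappa}$.

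For $g\in\cF_{T/2}$, let $\tilde\Psi(g)$ be the mean of $\Psi$ at the wall obtained from $[g]$ after time $t$. By $(C_t)$, it changes by at most $T^{-\kappa/3}$ when $g$ changes by a constant plus at most $t^{1/4-\kappa}/2$ on $|x|\le7R_t$. It therefore agrees, to this accuracy, with a bounded function $\hat\Psi$ of the height differences on a symmetric grid of mesh $t^{1/2-3\kappa}$ in this window. We set $\hat\Psi=0$ when no profile fits the grid values within $t^{1/4-\kappa}/10$. Equation~(\ref{eq:gauss}) yields
\begin{equation}\label{eq:average}
\E\Psi(g_{j+1}(x+\cdot))=G_j(p_{jt}f(x+\cdot))+O(T^{-\kappa/3}),\qquad G_j(q)=\E\hat\Psi(q+Z_{jt}).
\end{equation}

Inversion and spin reversal send $g$ to $g^*(x)=-g(-x)$. They exchange the top and bottom of the wall and shift time by $t_{1/2}$. By the restart rule and Lemma 2, these last two changes alter a mean height by $O(\rho)$. Moreover,
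\[
t^{1/4-a}\tilde\Psi_A(g)=\E H^+_{2t}[g](0)-p_t\E H^+_t[g](0)+O(\rho).
\]
Hence $\hat\Psi_A$ is odd under $g\mapsto g^*$, up to $O(T^{-\kappa/3})$. Linear profiles and the law of $Z$ are invariant under this map. For $\Psi=\Psi_A$ we conclude that
\begin{equation}\label{eq:nodrift}
G_j(q)=O(T^{-\kappa/3})\qquad\text{for every affine }q .
\end{equation}

Now measure times, lengths and heights in units of $t$, $\sqrt t$ and $t^{1/4}$. For $j\ge1$, the spectral density of $Z_j$ is $\Gamma(1-e^{-2Dk^2j})/2Dk^2\ge c/(1+k^2)$. Differentiating the Gaussian density bounds the first two derivatives of $G_j$ by $\log^CT$, with respect to the $C^1$ norm on the window. The $k$th derivative of $p_jf$ is $O(T^\delta j^{1/4-k/2})$ for $k\ge1$.

Let $c_j$ be the derivative of $G_j$ at zero in the direction $x^2/2$. In law, $Z_n$ is $Z_j$ plus an independent smooth field with slope of order $j^{-1/4}$. Thus $c_j-c_n$ and $G_j(0)-G_n(0)$ are $O(j^{-1/4}\log^CT)$. Expand Eq.~(\ref{eq:average}) about the tangent line of $p_jf$ and use Eq.~(\ref{eq:nodrift}). The largest remainder is a product of slope and curvature. We obtain
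\begin{align}
\E\Psi_A(g_{j+1}(x+\cdot))&=c_n\,(p_jf)''(x)+O(T^{3\delta}/j),\label{eq:meanerr}\\
\E\Psi_B(g_{j+1}(x+\cdot))&=G_n(0)+O(T^{2\delta}j^{-1/4}),\label{eq:varerr}
\end{align}
where each line uses its own $G$.

Insert Eq.~(\ref{eq:meanerr}) in Eq.~(\ref{eq:duhamel}). Since derivatives commute with the heat flow,
\[
\E g_j=p_jf+t^{-a}c_n\,j\,(p_jf)''+O(t^{-a}T^{4\delta}).
\]
The middle term is absorbed by choosing $D_T=D+t^{-a}c_n$. A last incomplete step contributes within the same error. In the original units this error is $O(t^{1/4-a}T^{4\delta})$, which is $o(T^{1/4-a})$ because $\delta\ll\alpha$. This proves $(A_T)$. The change in $D$ is too small to affect $(F_T)$.

For $(B_T)$, restrict the integral to distance $4R_T$. Dropping the drift in Eq.~(\ref{eq:duhamel}) changes it by $O(T^{1-a+2\alpha})$. The martingale increments are orthogonal, and step $j$ contributes a heat-kernel average of $\Gamma t+t^{1-a/2}\E\Psi_B$, with error $O(\rho N_tR_T)$. Put $\Gamma_T=\Gamma+t^{-a/2}G_n(0)$. By Eq.~(\ref{eq:varerr}), the total error is $O(t^{1-a/2}n^{3/4}T^{2\delta})=o(T^{1-a/2})$. This proves $(B_T)$.

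\emph{Droplets and $(E_T)$.} Call a translate of $\{|x|^b\le r,\ |y|\le r\}$ a ball of size $r$, and let $\tau^2\le r\le\tau^3$. A minus ball in a plus background lies below $f=\max(2r-\frac12|x|^b,-r)$ and above $-f$. For $u=Cr^{2/b}$, we have $N_u\ll r$ and $p_uf\le-r/2$. At earlier times, $p_sf\le2r$ everywhere and $p_sf\le-r/2$ for $|x|^b\ge Cr$. Apply $(F_u)$ to both walls. Likely, the difference from the plus process stays in a ball of size $Cr$ and vanishes by time $u\le Cr^4$.

Put $\eta_s=\Phi_{-1,s}(+)$ and $\xi_s=\Phi_{s-\tau,s}(+)$. For $s\ge\tau$, we have $\eta_s\le\pi_s^+\le\xi_s$. It suffices to find a time in $[\tau,T]$ at which the \emph{damage} $\{\eta\ne\xi\}$ is empty in the light cone of $(z,T)$. We may assume (i), which fails with probability $T^Ce^{-\tau}$.

Call $(z',s)$ \emph{bad} if $\Phi_{s-\tau-1,s}(+)(z')\ne\xi_s(z')$. Damage is empty at time $\tau-1$, is created only at bad points, and spreads along paths of rings. Select bad points in time order, keeping those more than $C\tau$ from all earlier selections. By independence and $(E_\tau)$, more than $m_0$ are selected with probability at most $(T^Ce^{-\log^2\tau})^{m_0}$. For a large constant $m_0$, this is $o(e^{-\log^2T})$.

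We now make successive attempts to remove the damage. Cover it by at most $m_0$ balls of a common size $r\ge\tau^2$. Enlarge and merge them until their enlargements to size $Cr$ are well separated. As long as no bad point occurs, the restart argument bounds the damage by that of these minus balls. They evolve separately as long as each remains confined.

End an attempt at the first bad point, at the first violation of confinement, or at time $u$. If it was unsuccessful, wait $C\tau$ and begin again. Each attempt increases $r$ by at most a constant factor, and at most $m_0$ attempts are ended by bad points. Any other failure has negligible conditional probability. More than $\log^{2/3}T$ such failures therefore have probability $O(\exp(-c\log^{13/6}T))$. With fewer, the sizes stay below $\tau^3$ and success comes before time $\tau^{13}<T$. Minus processes are treated in the same way. This proves $(E_T)$ and closes the induction.

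\emph{Proof of (a) and (b).} Sum $(E_t)$ over all $t$. The terms with $t\le T_1$ have an arbitrarily small sum by Sec.~\ref{sec:base}, and the tail is small for large $T_1$. Thus $\pi^+$ has an arbitrarily small density of minus spins at all integer times. Within one further unit of time, a minus spin requires an earlier one in its light cone or a thermally activated flip. This gives $Q_+\ge1-\epsilon_0$. The tail of the same sum gives the rate in (a). Equations~(\ref{eq:const}) and (\ref{eq:gauss}) give (b).

\subsection{Long periods}

Consider first the constant field $h_0$, with $\beta h_0$ large. Let $\mu_L^\pm$ be the Gibbs measures in the box of radius $L$ with $\pm$ boundary conditions. We show, in the spirit of Ref.~\cite{Schonmann}, that their central magnetizations differ by at most $e^{-cL}$.

Under $\mu_L^-$, suppose that the minus cluster of the boundary reaches the center. Let $V_r$ be its volume within radius $r$. Since $cL\le V_{L/2}\le V_L\le CL^2$, some $r\ge L/2$ has $B=V_{r+1}-V_r\le CV_r\log L/L$. Flipping the part of the cluster within radius $r$ lowers the energy by at least $2h_0V_r-8JB$. That part has at most $4B$ components, so there are at most $C^{V_r}L^{CB}$ choices for it. The event therefore has probability at most $e^{-cL}$. On its complement, conditioning on the cluster leaves plus boundary conditions around the center. The claim follows by monotonicity.

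Let $d_0(t)$ be the analogue of $d(t)$ in the constant field. We use the argument of Martinelli and Olivieri~\cite{MO}. The extreme processes differ somewhere in the box at time $t$ with probability at most $CL^2d_0(t)$. If they do, they differ at the center at time $2t$ with conditional probability at most $d_0(t)$. Otherwise, both agree in the box with a stationary process. Continue that process with plus and with minus boundary conditions. The resulting laws lie between $\mu_L^-$ and $\mu_L^+$. Hence
\begin{equation}
d_0(2t)\le CL^2d_0(t)^2+e^{-cL}.
\end{equation}
Finite-box comparison gives $d_0(t)\to0$. Choosing $L=C\log(1/d_0(t))$ then gives $d_0(2t)\le d_0(t)^{3/2}$ for large $t$. Thus $d_0$ decays faster than any power.

Return to the oscillating field, and let $t$ and $u$ be multiples of the period. Disagreement at time $t+u$ requires two things: the new marks fail to couple the extreme states, and a disagreement at time $t$ lies in the backward light cone determined by these marks. Independence gives
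\begin{equation}
d(t+u)\le\Lambda(u)\,d(t),\qquad
\Lambda(u)=\max_z\E\big[|{\rm cone}(z)|\,;\,\pi^+_u(z)\ne\pi^-_u(z)\big]\le Cu^2d(u)+Ce^{-u}.
\end{equation}
Exponential decay is therefore equivalent to $\Lambda(u)<1$ for some number of periods. This condition is open in $t_{1/2}$. It holds for large $t_{1/2}$, since $d(2t_{1/2})\le d_0(t_{1/2})$, and it fails for $t_{1/2}\le t_-$ by (a).

Let $t_c$ be the largest half-period at which it fails. Above $t_c$, the periodic state is unique and $Q=0$ by symmetry. At $t_c$, we have $\Lambda(u)\ge1$ for every number of periods, so $d(u)\ge cu^{-2}$. This proves (c).

\section{Conclusions}
\label{sec:conclusions}

We have proved that the kagome KIM in a symmetric square-wave field has a dynamically ordered phase and a dynamically disordered phase in infinite volume. This holds at low temperature for every $0<h_0<2J$, including the amplitude $h_0=0.3J$ used in Ref.~\cite{Vatansever}. The regime of exponential relaxation ends at a positive, finite half-period, where relaxation is no faster than a power law.

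At short periods, the proof also shows how equilibrium behavior emerges from the drive. Symmetry removes the drift of a wall at every slope, and the remaining corrections only renormalize $D$ and $\Gamma$. The walls belong to the Edwards--Wilkinson class~\cite{EW}, with roughness exponent $1/2$ and dynamic exponent $2$.

Our constants are not explicit, and the theorem does not reach the simulated temperature $0.8T_c$. We have not shown that order persists all the way up to $t_c$. The Ising values of the critical exponents at the transition remain numerical results.

\end{document}
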